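\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathcal P}
\newcommand{\FF}{\mathcal F}
\newcommand{\ov}{\overline}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\sign}{\operatorname{sign}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title{Common boundaries of Fatou components and buried points\\ for entire functions of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

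\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a transcendental entire function with finitely many singular values, and let $V$ be a component of an attracting or parabolic basin. We prove that the boundary of any other Fatou component contains at most one point accessible from $V$. In particular, basins of such functions never form Lakes of Wada. We deduce that Makienko's conjecture on buried points holds for every entire function of finite type whose Julia set is not the boundary of a Siegel disk, and that this includes all those with an attracting or parabolic cycle. The main tool is a landing theorem on the boundary of a basin which needs no assumption on the singular orbits, on the order of growth, or on the existence of dynamic rays.
\end{abstract}

\section{Introduction}

Let $f$ be a transcendental entire function, with Fatou set $F(f)$ and Julia set $J(f)$. We write $S(f)$ for the closure of the set of its critical and finite asymptotic values, and say that $f$ is of \emph{finite type} if $S(f)$ is finite. The \emph{postsingular set} and the \emph{escaping set} are
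\[
\PP(f):=\ov{\bigcup_{n\ge 0}f^n(S(f))},\qquad I(f):=\{z\in\C:\ f^n(z)\to\infty\}.
\]
Functions of finite type are the closest transcendental relatives of polynomials. The dynamics inside their Fatou components is completely classified \cite{EL92,GK86}, but much less is known about how these components meet.

In 1920 Fatou asked whether two Fatou components of a rational map can have the same boundary, when there are more than two components \cite[pp.~51--52]{Fa20}. Three or more disjoint domains with a common boundary are known as \emph{Lakes of Wada}. Mart\'i-Pete, Rempe and Waterman showed that wandering domains of entire functions can form Lakes of Wada \cite{MRW25}. They raised the corresponding problem for an invariant component $U$, asking whether every component of $\C\setminus\ov U$ has to meet $J(f)$.

The extreme case, in which the common boundary is the whole Julia set, is the subject of \emph{Makienko's conjecture}. A point of $J(f)$ is \emph{buried} if it lies on the boundary of no Fatou component. The conjecture says that buried points exist unless some Fatou component is completely invariant under $f^2$. See \cite{CMMR09} for rational maps and \cite{BD00,DF08,NZC06} for transcendental ones.

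We treat these problems for the following components.

\begin{defn}[Basin components and accessible points]
A Fatou component $V$ is a \emph{basin component} if the orbits of its points converge to an attracting (possibly superattracting) or parabolic cycle. A point $z\in\partial V\subset\C$ is \emph{accessible} from $V$ if some curve $\gamma:[0,1)\to V$ tends to $z$.
\end{defn}

For polynomials, bounded basin components are Jordan domains by a theorem of Roesch and Yin \cite{RY22}. Nothing of the kind holds in our setting. If an invariant basin of a transcendental entire function is unbounded, then the impression of each of its prime ends contains $\infty$ \cite{BW91}, so its boundary is far from locally connected. Our main result shows that the accessible part of the boundary is nevertheless almost disjoint from the closure of every other component.

\begin{mainthm}
Let $f$ be a transcendental entire function of finite type, let $V$ be a basin component, and let $W\ne V$ be any Fatou component. Then at most one point of $\partial W$ is accessible from $V$.
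\end{mainthm}

The bound is attained: the two immediate parabolic basins of $\sin z$ have $0$ as a common accessible boundary point. The first consequence settles Fatou's question for basins in finite type.

\begin{cor}[No Lakes of Wada]\label{cor:wada}
Let $f,V,W$ be as in the Main Theorem. Then $\partial V\cap\partial W$ has zero harmonic measure in $V$, and in particular $\partial V\not\subset\partial W$. If $f$ has no Siegel disks, then for every Fatou component $U$, every component of $\C\setminus\ov U$ meets $J(f)$.
\end{cor}

\begin{cor}[Buried points]\label{cor:buried}
Let $f$ be a transcendental entire function of finite type. Then exactly one of the following holds.
\begin{enumerate}
\item[\rm(1)] The buried points form a dense $G_\delta$ subset of $J(f)$, and buried repelling periodic points are dense in $J(f)$.
\item[\rm(2)] Some Fatou component is completely invariant under $f$.
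\item[\rm(3)] $J(f)$ is the boundary of a Siegel disk.
\end{enumerate}
In case {\rm(3)} there are no attracting or parabolic cycles, and some singular orbit is dense in $J(f)$.
\end{cor}

Thus Makienko's conjecture holds for every entire function of finite type which has an attracting or parabolic cycle, and for every one with no singular orbit dense in the Julia set. We do not know whether case (3) can occur, so the conjecture remains open in that one case.

The closest earlier results are the following. Ng, Zheng and Choi \cite{NZC06} proved Makienko's conjecture for meromorphic functions of finite type with locally connected Julia set. Rempe-Gillen and Sixsmith \cite{RS19} proved that an entire function of finite type has at most one completely invariant Fatou component. That statement is a special case of Corollary~\ref{cor:wada}, since such a component is a basin component with boundary $J(f)$.

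To prove the Main Theorem we cut the plane as one does for polynomial puzzles: we follow curves in $V$ up to the boundary, and continue from there to $\infty$ through $I(f)$. This requires points which can be reached both from the basin and from the escaping set. Benini and Rempe \cite{BR20} connect every repelling periodic point to $\infty$ through $I(f)$ when $\PP(f)$ is bounded. Benini and Fagella \cite{BF20} allow unbounded singular orbits and lose only finitely many cycles, but they work with compositions of functions of finite order, and assume that periodic rays land and that no singular value escapes along them. Theorem~\ref{thm:landing} provides uncountably many suitable points for every function of finite type.

Its proof uses the fundamental tails of \cite{BR20} and their decomposition into shrinking fundamental pieces from \cite{BF20}. We cannot assume that singular values stay away from the tails, so we select the tails instead. A point of the basin has exponentially many backward orbits in the basin, whereas each singular value lies in at most one tail of each level. This leaves room to avoid all singular values at all levels. Discarding inverse branches which meet singular values or have large area goes back to \cite{FLM83,Ly83}. Here it is done for all subwords of two different codings at once.

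Section~\ref{sec:background} collects known facts. In Section~\ref{sec:tails} we select the tails, and in Section~\ref{sec:landing} we prove the landing theorem. The Main Theorem is proved in Section~\ref{sec:main} and its corollaries in Section~\ref{sec:cor}.

\subsection*{Notation}
We write $\Ch$ for the Riemann sphere and $\D$ for the unit disk. Boundaries and closures are taken in $\C$. The length of a finite word $v$ is $|v|$, and $v|k$ is its prefix of length $k$. A \emph{subword} is a block of consecutive letters, possibly empty.

\section{Background}\label{sec:background}

\subsection*{Functions of finite type}
From now on $f$ is transcendental entire of finite type, and $S:=S(f)$. The map $f:\C\setminus f^{-1}(S)\to\C\setminus S$ is a covering. Each iterate $f^n$ is of finite type, with $S(f^n)\subset\bigcup_{0\le j<n}f^j(S)$, and has the same Fatou, Julia and escaping sets as $f$.

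\begin{thm}[\cite{EL92}; see also \cite{GK86}]\label{thm:EL}
Every Fatou component of $f$ is simply connected and eventually periodic. There are finitely many periodic components, and each is a basin component or a Siegel disk. Moreover $I(f)\subset J(f)$, and $f$ is bounded on some simple curve tending to $\infty$.
\end{thm}

We also use some classical facts, for which see \cite{Be93}. Repelling periodic points are dense in $J(f)$. The boundary of a Siegel disk lies in $\PP(f)$. By Montel's theorem, a closed forward invariant subset of $J(f)$ with non-empty relative interior equals $J(f)$.

If $U$ is an invariant basin component, with hyperbolic distance $d_U$, then
\begin{equation}\label{eq:contraction}
d_U(f^n(z),f^n(z'))\longrightarrow0\qquad\text{for all }z,z'\in U.
\end{equation}
This is clear for attracting basins. For parabolic ones it follows by comparison with an attracting petal on which $f$ is conjugate to $\zeta\mapsto\zeta+1$ in a right half-plane.

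\subsection*{Accessible points and crosscuts}
Let $G\subsetneq\C$ be a simply connected domain and $h:\D\to G$ a Riemann map. A \emph{crosscut} of $G$ is a simple open arc in $G$ whose two ends converge to points of $\partial G$, which may coincide. The following facts can be found in \cite[Chapters 1 and 2]{Po92}.
\begin{enumerate}
\item[(C1)] The map $h$ has a finite radial limit almost everywhere on $\partial\D$. Any given value is the radial limit only on a set of measure zero. The same is true of every non-constant bounded holomorphic function on $\D$.
\item[(C2)] If a curve $\gamma\subset G$ tends to $z\in\partial G$, then $h^{-1}(\gamma)$ tends to a point of $\partial\D$ at which $h$ has angular limit $z$.
\item[(C3)] If $\sigma$ is a crosscut of $G$, then $G\setminus\sigma$ has exactly two components, and $\sigma$ lies in the boundary of both.
\end{enumerate}

\subsection*{Two general lemmas}
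Fix a finite union $Z$ of repelling cycles with at least two points, and let $X:=\C\setminus Z$. The hyperbolic metric $\rho(z)|dz|$ of $X$ is complete and has finite area. We denote its distance and diameter by $d$ and $\diam$, and write $\area$ for its area measure, normalized so that $\area(X)=1$. Closed $d$-balls are compact subsets of $X$.

\begin{lem}[Area controls diameter]\label{lem:area}
Let $G\subset\C$ be a domain and $Q\subset G$ a compact set. There is $C>0$ such that $\diam\phi(Q)\le C\sqrt{\area\phi(G)}$ for every univalent map $\phi:G\to X$.
\end{lem}
\begin{proof}
Since $\log\rho$ is subharmonic, so is $(\rho\circ\phi)^2|\phi'|^2$. Its integral over $G$ is a fixed multiple of $\area\phi(G)$. By the mean value inequality, on each compact subset of $G$ the function $(\rho\circ\phi)|\phi'|$ is at most a constant times $\sqrt{\area\phi(G)}$. Finally, any two points of $Q$ are joined by a path of uniformly bounded Euclidean length in a fixed compact subset of $G$.
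\end{proof}

\begin{lem}[Preimages of unbounded continua]\label{lem:continuum}
If $K\subset\Ch$ is a continuum containing $\infty$, then $f^{-n}(K\cap\C)\cup\{\infty\}$ is a continuum for every $n\geq 1$.
\end{lem}
\begin{proof}
The set is compact. If it were disconnected, it would have a non-empty compact, relatively open subset not containing $\infty$. Since $f^n$ is open, the image of this subset would be compact and relatively open in $K$, and would not contain $\infty$. This is impossible because $K$ is connected.
\end{proof}

\section{Tails for an invariant basin}\label{sec:tails}

In this section and the next, $U$ is a basin component with $f(U)\subset U$. We label iterated preimages of a point $w\in U$ in two ways. One labelling records how they are joined to $w$ inside $U$, and the other how they are joined to $\infty$.

\subsection*{A binary tree in the basin}
The first labelling is a geometric coding tree, as in \cite{PZ94}. A singular orbit either misses $U$ or converges to a fixed point. Hence $\PP(f)\cap U$ is countable and closed in $U$, and $U\setminus\PP(f)$ is a domain.

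Since $U$ is a component of $f^{-1}(U)$, the map $f:U\setminus f^{-1}(S)\to U\setminus S$ is a covering. It has more than one sheet. Otherwise $f$ would be injective on $U$, and its image, being simply connected and containing $U\setminus S$, would be $U$. Then $f$ would be an isometry for $d_U$, contrary to \eqref{eq:contraction}.

Choose $w\in U\setminus\PP(f)$ with $f(w)\neq w$, and two distinct preimages $w_0,w_1\in U$ of $w$. They do not belong to $\PP(f)$. Take a simple polygonal arc $\alpha\subset U\setminus\PP(f)$ through $w,w_0,w_1$, and a simply connected domain $N$ with $\alpha\subset N\subset U\setminus\PP(f)$. All inverse branches of all iterates are defined on $N$.

For each finite word $v$ in the letters $0,1$ we define a \emph{vertex} $w_v\in f^{-|v|}(w)$, and we let $\psi_v$ be the branch of $f^{-|v|}$ on $N$ with $\psi_v(w)=w_v$. The definition is recursive:
\[
w_\emptyset:=w,\qquad w_{vi}:=\psi_v(w_i)\quad(i=0,1).
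\]
By induction $\psi_v(N)\subset U$. The arc $\psi_v(\alpha)$ contains $w_v$, $w_{v0}$ and $w_{v1}$.

\begin{lem}\label{lem:tree}
We have $f(w_{iv})=w_v$ for all $v$ and $i=0,1$. For each $n$, the $2^n$ domains $\psi_v(N)$ with $|v|=n$ are pairwise disjoint.
\end{lem}
\begin{proof}
We show by induction on $|v|$ that $w_{0v}$ and $w_{1v}$ are distinct preimages of $w_v$. This holds for the empty word. If it holds for $v$, then $f\circ\psi_{iv}=\psi_v$, and the branches $\psi_{0v},\psi_{1v}$ have disjoint images. Evaluating at $w_j$ gives the assertion for $vj$.

If two words of length $n$ differ for the last time in position $k$, it follows that their vertices have different images under $f^{k-1}$. So they define different branches of $f^{-n}$, and these have disjoint images.
\end{proof}

\subsection*{Addresses and tails}
Let $q:=\#S$ and $N_k:=q+2(5/4)^k$. Fix $L\ge1$ so large that
\begin{equation}\label{eq:L}
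\sum_{k\ge L}N_k\,(2/3)^{k-1}\le\frac12 .
\end{equation}
Take the curve given by Theorem~\ref{thm:EL}, remove an initial part, and prolong what remains backwards through finitely many points. In this way we obtain a simple curve $\delta$, joining a point of $\C$ to $\infty$ and including its finite endpoint, such that
\begin{equation}\label{eq:delta}
Z\cup\bigcup_{0\le k<L}f^k(S)\subset\delta,\qquad w\notin\delta,\qquad M_0:=\sup_{\delta}|f|<\infty .
\end{equation}
Let $\Omega:=\C\setminus\delta$. By the Schoenflies theorem, some homeomorphism of the plane maps $\delta$ to a half-line. Hence $\Omega$ is simply connected, and
\begin{equation}\label{eq:end}
\text{for each $M$ there is a domain $\Omega'\subset\Omega\cap\{|z|>M\}$ with $\Omega\setminus\Omega'$ bounded.}
\end{equation}
Since $f(Z)\subset Z\subset\delta$, every inverse branch of an iterate of $f$ on $\Omega$ takes values in $X$.

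Let $\FF$ be the set of branches of $f^{-1}$ on $\Omega$. If $\phi\in\FF$, then $\phi(\zeta)\in\Omega$ whenever $|\zeta|>M_0$, and $\phi(\zeta)\to\infty$ as $\zeta\to\infty$. So any finite composition of elements of $\FF$ is defined, with values in $\Omega$, at all $\zeta\in\Omega$ of sufficiently large modulus.

\begin{defn}[Regular addresses and their tails]
An \emph{address} is a finite word $s=\phi_1\dots\phi_k$ with letters in $\FF$. It is \emph{regular} if there is a holomorphic function $\Phi_s$ on $\Omega$ which agrees with $\phi_1\circ\dots\circ\phi_k$ at all points of sufficiently large modulus. Its \emph{tail} is then $\tau_s:=\Phi_s(\Omega)$. For the empty address, $\Phi_s$ is the identity.
\end{defn}

Let $s$ be regular of length $k$. By the identity theorem $f^k\circ\Phi_s=\mathrm{id}$. So $\Phi_s$ is univalent, and $\tau_s$ is a component of $f^{-k}(\Omega)$, since it is open and is cut out of $f^{-k}(\Omega)$ by the equation $\Phi_s(f^k(z))=z$.

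The tail determines $\Phi_s$, and hence the maps $f^j\circ\Phi_s$, which equal $\phi_{j+1}\circ\dots\circ\phi_k$ near $\infty$. These determine $\phi_k,\dots,\phi_1$ in turn. Therefore \emph{different regular addresses of the same length have disjoint tails}.

\begin{lem}[Pulling back a tail]\label{lem:pullback}
Suppose that $s$ is regular and $\tau_s\cap S=\emptyset$. Then $\phi s$ is regular for every $\phi\in\FF$, and $\phi\mapsto\Phi_{\phi s}(w)$ is a bijection from $\FF$ onto $f^{-1}(\Phi_s(w))$.
\end{lem}
\begin{proof}
By \eqref{eq:end} there is a domain $\Omega'\subset\Omega$ with $\Omega\setminus\Omega'$ bounded and $\Phi_s(\Omega')\subset\Omega\cap\tau_s$. Both $\Omega$ and $\tau_s$ are simply connected and contain no singular values. Hence agreement on the domain $\Phi_s(\Omega')$ defines a bijection between the branches $\phi$ of $f^{-1}$ on $\Omega$ and the branches $\chi$ of $f^{-1}$ on $\tau_s$. For corresponding branches we have $\Phi_{\phi s}=\chi\circ\Phi_s$.
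\end{proof}

\subsection*{Good words}
A binary word $v$ of length $k\ge L$ is \emph{forbidden} if $\area\psi_v(N)>(4/5)^k$. A regular address $s$ of length $k\ge L$ is \emph{forbidden} if $\area\tau_s>(4/5)^k$ or $\tau_s\cap S\ne\emptyset$.

By disjointness, the total number of forbidden binary words and forbidden addresses of length $k$ is at most $N_k$. By \eqref{eq:delta}, the tail of a regular address of length less than $L$ misses $S$. So Lemma~\ref{lem:pullback} applies to every regular address which is not forbidden.

\begin{defn}[Good words]
An address is \emph{admissible} if all its subwords are regular and not forbidden. A binary word $v$ is \emph{good} if none of its subwords is forbidden, and there is an admissible address $s(v)$ of length $|v|$ with $\Phi_{s(v)}(w)=w_v$.
\end{defn}

The address $s(v)$ is unique, because tails are disjoint. Applying $f$, we see that every suffix of a good word $v$ is good, and that its address is the corresponding suffix of $s(v)$.

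The next proof adapts a standard way of counting words which avoid a sparse list of subwords; compare \cite{Mi12,Ro20}.

\begin{prop}[Abundance of good words]\label{prop:count}
For every $n$ there are at least $(3/2)^n$ good words of length $n$.
\end{prop}
\begin{proof}
Let $g_n$ be their number, so that $g_0=1$. We prove by induction that $g_{n+1}\ge\frac32g_n$.

Let $v$ be good of length $n$, and let $i\in\{0,1\}$. By Lemmas~\ref{lem:tree} and~\ref{lem:pullback} there is a unique $\phi\in\FF$ with $\Phi_{\phi s(v)}(w)=w_{iv}$. Applying Lemma~\ref{lem:pullback} to the prefixes of $s(v)$, we find that all prefixes of $\phi s(v)$ are regular. So $iv$ is good unless a prefix of $iv$ or a prefix of $\phi s(v)$ is forbidden.

Suppose that there is such a prefix $p$, of length $k$. Let $v'$ be the suffix of $iv$ of length $n+1-k$. It is a suffix of $v$, hence good. We claim that the pair $(p,v')$ determines $iv$. If $p$ is a binary word, then $iv=pv'$. If $p$ is an address, then $\phi s(v)=p\,s(v')$. This address determines $w_{iv}$, and hence $iv$ by Lemma~\ref{lem:tree}.

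The induction hypothesis gives $g_{n+1-k}\le(2/3)^{k-1}g_n$. By \eqref{eq:L},
\[
g_{n+1}\ \ge\ 2g_n-\sum_{k=L}^{n+1}N_k\,g_{n+1-k}\ \ge\ \tfrac32\,g_n .\qedhere
\]
\end{proof}

\section{Shrinking of pieces and landing}\label{sec:landing}

We now prove the result on which the Main Theorem rests.

\begin{thm}[Landing on the boundary of a basin]\label{thm:landing}
Let $f$ be a transcendental entire function of finite type and let $U$ be an invariant basin component. There is an uncountable compact set $\Lambda\subset\partial U$, with $f(\Lambda)\subset\Lambda$, such that:
\begin{enumerate}
\item[\rm(a)] every $x\in\Lambda$ is accessible from $U$;
\item[\rm(b)] every $x\in\Lambda$ belongs to a continuum $K_x\subset\Ch$ with $\infty\in K_x$ and $K_x\setminus\{x,\infty\}\subset I(f)$;
\item[\rm(c)] $K_x\cap K_{x'}=\{\infty\}$ whenever $x\ne x'$.
\end{enumerate}
\end{thm}

Let $\kappa:=\sqrt{4/5}$. All constants below are independent of the words involved. A binary word or regular address of length $k$ which is not forbidden defines a domain of area at most $(5/4)^L\kappa^{2k}$; for $k<L$ this holds because $\area(X)=1$. By Lemma~\ref{lem:area} there is therefore $r_0>0$ such that
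\begin{equation}\label{eq:tree}
\diam\psi_{v|k}(\alpha)\le r_0\kappa^k\quad\text{and}\quad d(w_{v|k},w_v)\le r_0\kappa^k\qquad(v\text{ good},\ 0\le k\le|v|).
\end{equation}
The second bound is obtained by summing a geometric series. In the same way, for each compact $Q\subset\Omega$ there is $C(Q)>0$ such that
\begin{equation}\label{eq:pieces}
\diam\Phi_s(Q)\le C(Q)\,\kappa^{|s|}\qquad(s\text{ admissible}).
\end{equation}

Fix a curve $\eta\subset\Omega$ from $w$ to $\infty$. Let $\Omega'$ be given by \eqref{eq:end} for $M=M_0$, and choose $R_0>\max\{M_0,|w|\}$ with $\Omega\cap\{|z|\ge R_0\}\subset\Omega'$. Put
\[
A:=\eta\cup\{z:|f(z)|\ge R_0\},\qquad Q_R:=A\cap\{|z|\le R\}\quad(R\ge R_0).
\]
The set $A$ is closed in $\C$, and it lies in $\Omega$ because $R_0>M_0$. So $Q_R$ is a compact subset of $\Omega$. Fix $\zeta_*\in\eta$ with $|\zeta_*|=R_0$. Both $w$ and $\zeta_*$ belong to every $Q_R$.

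For a good word $v$ with $s(v)=\phi_1\dots\phi_n$ we write $\Phi^v_j:=\Phi_{\phi_1\dots\phi_j}$ and
\[
\eta_v:=\Phi^v_n(\eta).
\]
Thus $\eta_v$ is a curve in $X$ from $w_v$ to $\infty$. The sets $\Phi^v_j(Q_R)$ play the role of the fundamental pieces of \cite{BF20}.

Since $\phi_j(\Omega')\subset\Omega$, the identity theorem gives $\Phi^v_j=\Phi^v_{j-1}\circ\phi_j$ on $\Omega'$. Hence
\begin{equation}\label{eq:step}
\phi_j(\zeta)\in A\quad\text{and}\quad\Phi^v_j(\zeta)=\Phi^v_{j-1}(\phi_j(\zeta))\qquad\text{for }\zeta\in A,\ |\zeta|\ge R_0 .
\end{equation}
In particular,
\begin{equation}\label{eq:cover}
\Phi^v_j(A)\subset\Phi^v_j(Q_R)\cup\Phi^v_{j-1}(A)\qquad(1\le j\le n,\ R\ge R_0).
\end{equation}

Although the alphabet $\FF$ is infinite, good words use only a bounded part of it.

\begin{lem}[Good words have bounded addresses]\label{lem:bounded}
There is $R_1\ge R_0$ such that $|\phi(\zeta_*)|\le R_1$ for every letter $\phi$ in the address of a good word.
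\end{lem}
\begin{proof}
Suffixes of good words are good, so it suffices to consider the first letter $\phi_1$ of $s(v)$. Let $n=|v|$ and $r_1:=C(Q_{R_0})/(1-\kappa)$. By \eqref{eq:pieces}, the diameters of the sets $\Phi^v_j(Q_{R_0})$ with $2\le j\le n$ add up to less than $r_1$. So the values of $d(w_v,\cdot)$ on these sets do not cover $[0,r_1]$.

On the other hand $d(w_v,\cdot)$ takes every non-negative value on $\eta_v$, because $d$ is complete. Hence some $z\in\eta_v$ with $d(w_v,z)\le r_1$ lies in none of these sets. By \eqref{eq:cover}, $z\in\phi_1(A)$.

Let $B$ be the closed $d$-ball of radius $r_0+r_1$ about $w$. By \eqref{eq:tree} we have $z\in B$, so $f(z)$ belongs to
\[
Q:=(A\cap f(B))\cup\{\zeta_*\}.
\]
This is a compact subset of $\Omega$ which does not depend on $v$. As $z=\phi_1(f(z))$, estimate \eqref{eq:pieces} gives $d(w,\phi_1(\zeta_*))\le r_0+r_1+C(Q)$. The lemma follows because $d$-balls are bounded in $\C$.
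\end{proof}

\begin{lem}[Shrinking of pieces]\label{lem:shrinking}
For each $R\ge R_1$ there is $C_R>0$ such that, for every good word $v$ of length $n$ and every $1\le k\le n$:
\begin{enumerate}
\item[\rm(i)] $d(\Phi^v_k(w),w_v)\le C_R\kappa^k$;
\item[\rm(ii)] if $z\in\eta_v$ and $d(z,w_v)>C_R\kappa^k$, then $z\in\Phi^v_j(A)$ and $|f^j(z)|>R$ for all $k\le j\le n$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq:step} and Lemma~\ref{lem:bounded}, the point $\Phi^v_j(\zeta_*)$ belongs to both $\Phi^v_j(Q_R)$ and $\Phi^v_{j-1}(Q_R)$. Moreover $w_v\in\Phi^v_n(Q_R)$. Put $C_R:=C(Q_R)/(1-\kappa)$. By \eqref{eq:pieces}, every point of $\bigcup_{j=k}^n\Phi^v_j(Q_R)$ is within distance $C_R\kappa^k$ of $w_v$. This gives (i).

A point $z$ as in (ii) lies in $\Phi^v_n(A)$ but not in this union. By \eqref{eq:cover} and descending induction, $z\in\Phi^v_j(A\setminus Q_R)$ for $k\le j\le n$.
\end{proof}

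\subsection*{Proof of Theorem~\ref{thm:landing}}
Let $\Lambda$ be the set of all limits of sequences $(w_{v^n})$, where the words $v^n$ are good and $|v^n|\to\infty$. By \eqref{eq:tree}, vertices of good words lie within distance $r_0$ of $w$, so $\Lambda$ is a compact subset of $X$. It is forward invariant because suffixes of good words are good.

For each $x\in\Lambda$ fix such a sequence with $w_{v^n}\to x$. Passing to a subsequence, we may assume that $v^n$ converges letter by letter to an infinite word $\mathbf v$. We may also assume that the continua $\eta_{v^n}\cup\{\infty\}$ converge in the Hausdorff metric of $\Ch$. Their limit $K_x$ is a continuum containing $x$ and $\infty$.

\begin{claim}
The point $x$ lies in $\partial U$ and is accessible from $U$.
\end{claim}
\begin{proof}
The arc $\psi_{\mathbf v|k}(\alpha)\subset U$ contains $w_{\mathbf v|k}$ and $w_{\mathbf v|(k+1)}$. By \eqref{eq:tree}, its diameter and $d(w_{\mathbf v|k},x)$ are both at most $r_0\kappa^k$. Joining consecutive vertices along these arcs, we get a curve in $U$ which tends to $x$.

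If $x$ were in $U$, the iterates of $f$ would converge uniformly near $x$ to a fixed point. This is impossible, since $f^{|v^n|}(w_{v^n})=w$ and $w$ is not fixed.
\end{proof}

\begin{claim}
The continua $K_x$ satisfy (b) and (c).
\end{claim}
\begin{proof}
Let $z\in K_x\setminus\{x,\infty\}$, and take $z_n\in\eta_{v^n}$ with $z_n\to z$. There is $\epsilon>0$ with $d(z_n,w_{v^n})>\epsilon$ for large $n$. Given $R\ge R_1$, choose $k\geq 1$ with $C_R\kappa^k<\epsilon$. Letting $n\to\infty$ in Lemma~\ref{lem:shrinking}(ii), we obtain
\[
f^j(z)\in A\quad\text{and}\quad|f^j(z)|\ge R\qquad\text{for all }j\ge k.
\]
As $R$ is arbitrary, $z\in I(f)$. This proves (b).

Now take $R=R_1$ and fix $j\ge k$. Then $z$ lies in a component $T_j(z)$ of the open set $f^{-j}(\Omega)$. For large $n$ this component contains $z_n$, so it is the tail $\Phi^{v^n}_j(\Omega)$ by Lemma~\ref{lem:shrinking}(ii). Thus $T_j(z)$ contains exactly one point $p_j(z)$ of $f^{-j}(w)$, and $d(p_j(z),x)\le C_{R_1}\kappa^j$ by Lemma~\ref{lem:shrinking}(i).

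Hence $x=\lim_jp_j(z)$ is determined by $z$, and $K_x\cap K_{x'}$ contains no escaping point when $x\ne x'$. Points of $\Lambda$ have bounded orbits, so (b) shows that the intersection contains neither $x$ nor $x'$. This proves (c).
\end{proof}

\begin{claim}
The set $\Lambda$ is uncountable.
\end{claim}
\begin{proof}
We use an entropy argument in the manner of \cite{MP77}. The sets
\[
Y_0:=\Lambda\cup\{w_v:v\text{ good}\},\qquad Y:=Y_0\cup\ov{\{f^k(w):k\ge0\}}
\]
are compact, $f(Y)\subset Y$, and $Y\setminus\Lambda$ is countable. Let $c$ be the number of critical points in $Y_0$, and let $D$ be the largest local degree of $f$ on $Y_0$. Choose an integer $m$ with $D^{c/m}<3/2$.

None of these critical points is periodic, because each lies in $J(f)$ or is eventually mapped to $w$. So we can surround them by open disks, each of which is visited at most once in any $m$ consecutive steps of an orbit. By compactness there is $\epsilon>0$ with the following property: on the Euclidean disk of radius $\epsilon$ about any $y\in Y_0$, the map $f$ is at most $D$-to-one, and it is injective if $y$ is in none of the chosen disks.

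Let $v$ be good of length $n$. Consider the points $z\in f^{-n}(w)$ with $|f^j(z)-f^j(w_v)|<\epsilon$ for $0\le j<n$. Recovering $z$ from $w$ by successive preimages, we see that there are at most $D^{c(n/m+1)}$ of them. By Lemma~\ref{lem:tree} and Proposition~\ref{prop:count}, $Y$ therefore contains an $(n,\epsilon)$-separated set with at least
\[
(3/2)^n\,D^{-c(n/m+1)}
\]
points. So $f|_Y$ has positive topological entropy. By the variational principle \cite{Wa82} it has an ergodic measure of positive entropy. Such a measure has no atoms, so $Y$ is uncountable, and hence so is $\Lambda$.
\end{proof}

This completes the proof of Theorem~\ref{thm:landing}.

\section{Accessible points on a common boundary}\label{sec:main}

In this section we prove the Main Theorem. Replacing $f$ by an iterate, we may assume that $f(V)\subset U$, where $U$ is an invariant basin component. Suppose for a contradiction that two distinct points $y,y'\in\partial W$ are accessible from $V$.

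Let $E$ be the union of the forward orbits of $y$, $y'$ and the singular values, including these points themselves. It is countable. By Theorem~\ref{thm:landing} there are distinct $x_1,x_2\in\Lambda$ such that the continuum
\[
K:=K_{x_1}\cup K_{x_2}\subset J(f)\cup\{\infty\}
\]
misses $E$. Let $h:\D\to V$ and $h_0:\D\to U$ be Riemann maps.

\begin{lem}[Preimages of landing points fill the circle]\label{lem:dense}
Let $I\subsetneq\partial\D$ be a non-empty open arc. For all sufficiently large $n$, there is a point of $I$ at which $h$ has a radial limit belonging to $f^{-n}(\{x_1,x_2\})$.
\end{lem}
\begin{proof}
By (C2), $x_1$ and $x_2$ are the angular limits of $h_0$ at two distinct points $\xi_1,\xi_2\in\partial\D$. Define $u:U\to(0,1)$ by letting $u\circ h_0$ be the harmonic measure of one of the arcs between $\xi_1$ and $\xi_2$. Each level set $\{u=t\}$ is the image under $h_0$ of a circular arc which meets $\partial\D$ transversally at $\xi_1$ and $\xi_2$. So it is a crosscut of $U$ with endpoints $x_1,x_2$. Choose $t\in(0,1)$ such that the closed arc $\beta:=\{u=t\}\cup\{x_1,x_2\}$ misses $E$.

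For each $n\ge1$, the arc $\beta$ has a simply connected neighborhood free of singular values of $f^n$. Hence every component of $f^{-n}(\beta)$ is an arc, $f^n$ is conformal near it, and only finitely many components meet a given bounded set. So $\{z\in V:u(f^n(z))=t\}$ is a disjoint union of crosscuts of $V$ with endpoints in $f^{-n}(\{x_1,x_2\})$. The function $u\circ f^n-t$ changes sign across each of them.

Consider the harmonic function $u_n:=u\circ f^n\circ h$ on $\D$. By (C1), at almost every point of $\partial\D$ the map $h$ has a finite radial limit, and $h_0^{-1}\circ f^n\circ h$ has a radial limit different from $\xi_1,\xi_2$. Call such points \emph{typical}. The first limit lies in $J(f)$, so the second lies in $\partial\D$. Therefore $u_n$ has radial limit $0$ or $1$ at every typical point.

We claim that both values occur in $I$ when $n$ is large. The argument is the familiar one for exactness of inner functions; compare \cite{DM91}. Choose $a\in\D$ so close to a point of $I$ that $(1-|a|^2)/|\xi-a|^2\le1/2$ for all $\xi\in\partial\D\setminus I$. If $u_n$ has limit $0$ almost everywhere on $I$, the Poisson formula gives $u_n(a)\le u_n(0)/2$. But by Harnack's inequality in $U$ and \eqref{eq:contraction},
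\[
\Big|\log\frac{u_n(a)}{u_n(0)}\Big|\le d_U\big(f^n(h(a)),f^n(h(0))\big)\longrightarrow0 .
\]
The same reasoning applies to $1-u_n$, and the claim follows.

Fix a large $n$, and typical points $a_0,a_1\in I$ at which $u_n$ has limits $0$ and $1$. Let $\ell\subset\D$ be the union of the radii to $a_0$ and $a_1$. The curve $h(\ell)$ is bounded, so it meets only finitely many of the above crosscuts, say $\sigma_1,\dots,\sigma_r$, and it meets none of them near its ends. Let $e_i$ be equal to $1$ on one component of $V\setminus\sigma_i$ and to $-1$ on the other. The product
\[
\sign(u\circ f^n-t)\cdot e_1\cdots e_r
\]
extends to a locally constant function near $h(\ell)$, because exactly two of its factors change sign across each $\sigma_i$. The first factor takes different values near the two ends of $h(\ell)$, so some $e_i$ does too.

By (C2), $h^{-1}(\sigma_i)$ is a crosscut of $\D$. It separates the two ends of $\ell$, so one of its endpoints lies in the closed subarc of $I$ between $a_0$ and $a_1$. By (C2) again, the radial limit of $h$ there is an endpoint of $\sigma_i$.
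\end{proof}

\begin{proof}[Proof of the Main Theorem]
By (C2), $y$ and $y'$ are the radial limits of $h$ at distinct points $\xi,\xi'\in\partial\D$. Apply Lemma~\ref{lem:dense}, with the same large $n$, to both components of $\partial\D\setminus\{\xi,\xi'\}$. We obtain points $\zeta_1,\zeta_2$, one in each component, at which $h$ has finite radial limits in
\[
K^*:=f^{-n}(K\cap\C)\cup\{\infty\}.
\]
By Lemma~\ref{lem:continuum}, $K^*$ is a continuum in $J(f)\cup\{\infty\}$. It contains neither $y$ nor $y'$, because $K\cap E=\emptyset$.

Let $G$ be the component of $\Ch\setminus K^*$ which contains $V$. It is simply connected, and it contains $y$ and $y'$. Let $\sigma$ be the image under $h$ of the union of the radii to $\zeta_1$ and $\zeta_2$. This is a crosscut both of $V$ and of $G$. By (C3), each of the two components of $G\setminus\sigma$ meets $V$. Hence the two components of $V\setminus\sigma$ lie in different components of $G\setminus\sigma$.

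Since $\zeta_1,\zeta_2$ separate $\xi$ from $\xi'$, the point $y$ is in the closure of one component of $V\setminus\sigma$ and $y'$ is in the closure of the other. Neither point is on $\sigma$. So $y$ and $y'$ lie in different components of $G\setminus\sigma$, and therefore in different components of the open set $\Ch\setminus(K^*\cup\sigma)$.

However, $W$ is connected, is disjoint from $K^*\cup\sigma$, and has both $y$ and $y'$ in its closure. This contradiction proves the theorem.
\end{proof}

\section{Lakes of Wada and buried points}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:wada}]
Harmonic measure in $V$ is the image of normalized Lebesgue measure on $\partial\D$ under the radial limits of a Riemann map. Finite radial limits are accessible from $V$, so at most one point of $\partial W$ occurs among them. By (C1) this point has measure zero, and so does $\infty$. This proves the first assertion.

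Now suppose that $f$ has no Siegel disks, and that a component $O$ of $\C\setminus\ov U$ misses $J(f)$. Since $\partial O\subset\partial U\subset J(f)$, the set $O$ is a Fatou component different from $U$. By Theorem~\ref{thm:EL} it is a basin component, so the inclusion $\partial O\subset\partial U$ contradicts the first assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:buried}]
Let $B$ be the union of the boundaries of the finitely many periodic Fatou components. It is closed and forward invariant. By Theorem~\ref{thm:EL}, every point of $J(f)$ which is not buried is eventually mapped into $B$.

Suppose first that $B$ is nowhere dense in $J(f)$. Then so is every $f^{-n}(B)$, because $f$ is open and $J(f)$ is completely invariant. The buried points form a $G_\delta$ set, and this set is dense in $J(f)$ by Baire's theorem. A repelling periodic point outside $B$ never enters $B$, so it is buried. Such points are dense in $J(f)$, and (1) holds.

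Otherwise the boundary of some periodic component $U$ has non-empty interior in $J(f)$. It is forward invariant under an iterate of $f$, so $\partial U=J(f)$. By Corollary~\ref{cor:wada}, there is no basin component different from $U$.

If $U$ is a basin component, then $f(U)$ and $f^{-1}(U)$ are contained in unions of basin components, and hence in $U$. So (2) holds.

If $U$ is a Siegel disk, then (3) holds and there are no attracting or parabolic cycles. Moreover $J(f)\subset\PP(f)$, so $J(f)$ is the union of the finitely many closed forward invariant sets
\[
J(f)\cap\ov{\{f^n(s):n\ge0\}},\qquad s\in S.
\]
One of them has non-empty relative interior, and therefore equals $J(f)$. The corresponding singular value lies in $J(f)$, since an orbit in $F(f)$ accumulates at only finitely many points of $J(f)$. Its orbit is thus dense in $J(f)$.

It remains to see that the three cases exclude one another. In cases (2) and (3) some Fatou component has boundary $J(f)$, so there are no buried points. A completely invariant component is not a Siegel disk, because $f$ is not injective on it. So it is a basin component, and there are none in case (3).
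\end{proof}

\end{document}
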